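\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb C^\times}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\ex}{{\textstyle\bigwedge}}

\title{Binary forms and Bernstein--Sato polynomials}
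\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Bernstein--Sato polynomial of the resultant of two binary
forms of arbitrary degrees, and that of the discriminant of a binary form
of arbitrary degree, including the multiplicities of all the roots.
\end{abstract}

\maketitle

\section{Introduction}

The goal of this note is a closed formula for the Bernstein--Sato
polynomials of the two basic invariants of binary forms: the resultant and
the discriminant.

\subsection{Bernstein--Sato polynomials}
Let $f$ be a nonconstant complex polynomial, and let $\CD$ be the ring of
polynomial differential operators. The {\em Bernstein--Sato polynomial}
$b_f(s)$ is the monic polynomial of least degree such that
$b_f(s)f^s\in\CD[s]f^{s+1}$. Its roots are negative rational
numbers~\cite{ka}. Most closed formulas for non-isolated singularities come
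from prehomogeneous vector spaces, see~\cite{ki},~\cite{lo}. We will use two
formulas of a different origin. Opdam~\cite{op} proved that the
Bernstein--Sato polynomial of the discriminant of a {\em monic} polynomial
of degree $n$ is
\begin{equation}\label{opdam}
O_n(s):=\prod_{1\leq j<k\leq n}\Big(s+\frac12+\frac jk\Big).
\end{equation}
Walters~\cite{wa} proved that the Bernstein--Sato polynomial of the function
$\det(v,Mv,\ldots,M^{m-1}v)$ on $\mathfrak{gl}_m\times\BC^m$ is
\begin{equation}\label{walters}
B_m(s):=\prod_{0\leq j<k\leq m}\Big(s+1+\frac jk\Big).
\end{equation}

Let $V_n$ be the space of binary forms of degree $n$. We denote by $R_{m,n}$
the resultant on $V_m\times V_n$, and by $\Delta_n$ the discriminant on $V_n$.
The polynomials $\Delta_2,\Delta_3,R_{1,1},R_{2,2}$ are relative invariants
of prehomogeneous spaces, and their Bernstein--Sato polynomials are
classical~\cite{ki}. The case of $R_{1,n}$ reduces to a monomial ideal
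by~\cite{mu}. Another invariant of binary forms, the Hankel determinant, is
treated in~\cite{li}. As far as we know, no formula for general $R_{m,n}$ or
$\Delta_n$ has been proved or conjectured.

\subsection{The resultant}
We prove in Theorem~\ref{main} that for $1\leq m<n$
\begin{equation}\label{mn}
b_{R_{m,n}}(s)=B_m(s)\prod_{j=1}^{n}\Big(s+\frac{m+j}n\Big),
\end{equation}
while for equal degrees
\begin{equation}\label{nn}
b_{R_{n,n}}(s)=B_n(s)\prod_{\substack{1\leq j\leq n\\ \gcd(j,n)=1}}
\Big(s+1+\frac jn\Big).
\end{equation}
The factor $B_m$ accounts for the points where the first form is nonzero,
and it is deduced without much trouble from Walters' theorem. The problem is
to find what happens where this form vanishes. As a consequence
of~\eqref{mn},~\eqref{nn}, the strong monodromy conjecture holds, with
multiplicities, for the $p$-adic zeta functions of resultants
(Corollary~\ref{igusa}).

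\subsection{The discriminant}
We prove in Theorem~\ref{disc} that for $n\geq2$
\begin{equation}\label{dn}
b_{\Delta_n}(s)=O_n(s)\prod_{\substack{1\leq j\leq n-1\\ \gcd(j,n-1)=1}}
\Big(s+\frac12+\frac j{n-1}\Big).
\end{equation}
So for $n\geq3$ the passage from monic polynomials to binary forms creates no
new roots, and doubles exactly $\varphi(n-1)$ of the old ones.

\subsection{Nearby cycles}
For a fixed class in $\BQ/\BZ$, the modules $\CD[s]f^{s+k}$ define a
filtration of the nearby cycles of $f$. The multiplicities of the roots of
$b_f$ in this class are the nilpotency orders of the logarithm of monodromy
on the graded pieces. A standard argument with the Euler vector field shows
that the vanishing of a form raises a multiplicity by at most one. Lower
bounds come from the weights in the cohomology of spaces of rational
functions and of braid groups with rank one coefficients. These cohomology
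groups were computed in~\cite{ss} and~\cite{dps}.

It remains to locate the filtration, and this takes most of
Section~\ref{central}. We exclude the roots $\leq-2$ of $b_{R_{m,n}}$ by
restricting from $R_{n-1,n}$ and eliminating the normal derivatives.
Next, a Jordan block of monodromy may contribute to a single root, or to two
roots differing by $1$. To decide between these possibilities, we identify a
submodule of the nearby cycles with an exterior power of the Burau
representation. For equal degrees we use the Szeg\H o recursion for
orthogonal polynomials on the circle. The discriminant is treated in
Section~\ref{last}. There the filtration is trivial, thanks to the symmetry
theorem of Narv\'aez Macarro~\cite{nm}.

\section{Setup and notations}

\subsection{Binary forms}\label{forms}
We write the elements of $V_m$ and $V_n$ as polynomials
$P=\sum_{i\leq m}p_it^i$ and $Q=\sum_{i\leq n}q_it^i$. If
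$P=p_m\prod(t-x_i)$, then $R_{m,n}(P,Q)=p_m^n\prod Q(x_i)$. Nonzero constant
factors will be ignored. We denote by $A_n\subset V_n$ the affine space of
monic polynomials. We set $X_k:=A_k\times V_{k-1}\simeq\BA^{2k}$, and let
$\rho_k(P,Q)$ be the determinant of multiplication by $Q$ on $\BC[t]/(P)$.
Thus $\rho_k$ is the resultant on $X_k$; by convention $X_0$ is a point and
$\rho_0=1$. The open set $\Rat_k:=\{\rho_k\neq0\}$ is the space of based
rational functions of degree $k$. If the coefficients of $t^i$ are given
weight $k-i$, then $\rho_k$ is weighted homogeneous with center $(t^k,0)$.

\begin{Lem}\label{local}
Let $m\leq n$.

a) The open set $\{p_m\neq0\}\subset V_m\times V_n$ is isomorphic to
$\Gm\times X_m\times\BA^{n+1-m}$, in such a way that $R_{m,n}=p_m^n\rho_m$.
Its $GL_2$-translates cover $\{P\neq0\}$.

b) Suppose $P,Q\neq0$. For $x\in\BP^1$ let $k_x$ be the smaller of their
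orders of vanishing at $x$. The germ of $R_{m,n}$ at $(P,Q)$ is a unit times
the pullback of $\prod_x\rho_{k_x}$ under an analytic submersion to
$\prod_xX_{k_x}$ which takes $(P,Q)$ to the product of the centers.
\end{Lem}

\begin{proof}
a) Divide $Q$ by $P/p_m$ with remainder.

b) We may assume that $\infty$ is not a root. The nearby forms factor
analytically into a scalar and monic factors $P_x$, resp.\ $Q_x$, with roots
close to $x$. The resultant is bimultiplicative, and the resultant of $P_x$
and $Q_y$ is a unit for $x\neq y$. Now reduce the larger of $P_x,Q_x$ modulo
the smaller one.
\end{proof}

Recall that $b_f$ is the least common multiple of the local Bernstein--Sato
polynomials. The latter do not change under submersions or multiplication of
$f$ by a unit.

\subsection{Lattices}\label{lattices}
We recall a construction from~\cite{bb},~\cite{gi}. Let $f$ be a
nonconstant function on a smooth connected affine variety $X$ of dimension
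$d$, and let $\jmath\colon U=\{f\neq0\}\hookrightarrow X$. Fix $\sigma\in\BQ$.
We set $\eps:=s-\sigma$, $\CO:=\BC[s]_{(\eps)}$, and
$$
\Lambda_k:=\CO\otimes_{\BC[s]}\CD[s]f^{s+k},\qquad k\in\BZ.
$$
The multiplicity $\mu(\sigma+k)$ of $\sigma+k$ as a root of $b_f$ is the least
$e\geq0$ such that $\eps^e\Lambda_k\subset\Lambda_{k+1}$. The decreasing chain
$\Lambda_k$ stabilizes at both ends, to
$\Lambda_{-\infty}=\CO\otimes\BC[U]f^s$ and to $\Lambda_\infty$. We set
$$
J_*:=\Lambda_{-\infty}/\eps\Lambda_{-\infty}=\BC[U]f^\sigma,\qquad
J_!:=\Lambda_\infty/\eps\Lambda_\infty,\qquad
\Psi:=\Lambda_{-\infty}/\Lambda_\infty.
$$
Let $L$ be the rank one local system on $U$ defined by $f^\sigma$. It is the
pullback under $f$ of the local system on $\Gm$ with monodromy
$\lambda:=\exp(-2\pi i\sigma)$. We identify regular holonomic $\CD$-modules
with perverse sheaves. Then $J_*=R\jmath_*L[d]$, $J_!=\jmath_!L[d]$, and $\Psi$
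is the sheaf of unipotent nearby cycles of $L[d]$. Up to a nonzero scalar,
$\eps$ is the logarithm of monodromy. The kernel and cokernel of $\eps$ on
$\Psi$ are those of $J_!\to J_*$.

We denote by $\nu$ the least integer such that $\eps^\nu\Psi=0$. If
$\Lambda_{-\infty}=\Lambda_0$ and $\Lambda_1=\Lambda_\infty$, then
$\mu(\sigma)=\nu$.

\subsection{Weights}\label{weights}
The local system $L$ is a direct summand of the direct image of the constant
sheaf under a cyclic covering. We give it weight $0$ and use the formalism of
weights of~\cite{sa}. The weight filtration of $\Psi$ is the monodromy
filtration centered at $d-1$. This has the following consequences.

a) The weights of $J_*$ are $\leq d+\nu$, and those of $J_!$ are $\geq d-\nu$.
In particular, if a stalk of $R^q\jmath_*L$ has a nonzero piece of weight $w$,
then $\nu\geq w-q$.

b) If $\eps^{a+1}\Psi=0$, then the submodule
$\eps^a\Psi\subset\ker\eps\subset J_!$ is pure of weight $d-1-a$.

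c) Let $f$ be weighted homogeneous on $\BA^d$ with positive weights. The stalk
of $R\jmath_*L$ at $0$ is $H^\bullet(U,L)$, and the largest quotient of $J_*$
supported at $0$ is $H^d(U,L)\otimes\delta_0$. Its weights are $\geq d+1$,
since $W_dJ_*$ is the minimal extension of $L[d]$.

\subsection{Homogeneous functions}\label{homog}
Let $X=\BA^c\times Y$, and let $f$ be homogeneous of degree $e>0$ in the
coordinates $x_1,\ldots,x_c$ of $\BA^c$. We set $Z:=\{0\}\times Y$, with the
embedding $\imath\colon Z\to X$ and the projection $\pi\colon X\to Z$. On
complexes monodromic for the dilations of $\BA^c$ we have
$\imath^*\simeq\pi_*$ and $\imath^!\simeq\pi_!$ (the contraction principle).

\begin{Lem}\label{euler}
Let $S\neq0$ be a subquotient of the $\CO\otimes\CD$-module
$\Lambda_{-\infty}$ supported on $Z$. Then $e\sigma\in\BZ$ and $\eps S=0$.
If $S$ is a quotient of $\Lambda_k$, then $\sigma+k\leq-c/e$.
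\end{Lem}

\begin{proof}
Let $E=\sum x_i\partial_i$. The operator $E-es$ is semisimple with integral
eigenvalues on $\Lambda_{-\infty}$, hence on $S$. By Kashiwara's equivalence,
$S$ is generated by the common kernel $S^0$ of the $x_i$, and $E=-c$ on $S^0$.
So $es$ is semisimple on $S^0$ with integral eigenvalues. As $S^0$ is an
$\CO$-module, the only possible eigenvalue of $s$ is $\sigma$. If $S$ is a
quotient of $\Lambda_k$, then some $x^\alpha f^{s+k}$ maps to a nonzero element
of $S^0$, and we get $e(\sigma+k)+|\alpha|=-c$.
\end{proof}

\begin{Cor}\label{bounds}
Suppose that the Bernstein--Sato polynomial of $f|_{X\setminus Z}$ vanishes to
order $a\geq0$ at $\sigma$, and has no other roots in $\sigma+\BZ$.

a) We have $a\leq\mu(\sigma)\leq\nu\leq a+1$.

b) For $k\neq0$ we have $\mu(\sigma+k)\leq1$. Moreover, $\mu(\sigma+k)=0$ if
$\sigma+k>-c/e$ or $e\sigma\notin\BZ$.

c) Suppose that $J_*$ has no nonzero quotient supported on $Z$, e.g.\ that
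$e\sigma\notin\BZ$. Then $\Lambda_{-\infty}=\Lambda_0$ and $\mu(\sigma)=a$.
\end{Cor}

\begin{proof}
The modules $\eps^a\Psi$, $\Lambda_{-\infty}/\Lambda_0$, and
$\Lambda_k/\Lambda_{k+1}$ for $k\neq0$ are supported on $Z$, so
Lemma~\ref{euler} applies to them. This gives a) and b). The first two modules
are quotients of $\Lambda_{-\infty}$ killed by $\eps$, hence quotients of
$J_*$. This gives c).
\end{proof}

\subsection{An example}
Let $V_2$ be equipped with the quadratic form $\Delta_2$. Then $R_{2,2}$ is
the Gram determinant of two vectors, a relative invariant of
$SO_3\times GL_2$. Formula~\eqref{nn} gives the known answer
$(s+1)^2(s+\frac32)^2$. For the binary cubic,~\eqref{dn} gives the known
answer $(s+\frac56)(s+1)^2(s+\frac76)$. For the binary quartic it gives
$(s+\frac34)(s+\frac56)^2(s+1)^2(s+\frac76)^2(s+\frac54)$.

\subsection{Another example}
According to~\eqref{mn},
\begin{align*}
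b_{R_{2,4}}&=(s+\tfrac34)(s+1)^3(s+\tfrac54)(s+\tfrac32)^2,\\
b_{R_{2,6}}&=(s+\tfrac12)(s+\tfrac23)(s+\tfrac56)(s+1)^3(s+\tfrac76)
(s+\tfrac43)(s+\tfrac32).
\end{align*}
For $\lambda=-1$ we have $\nu=2$ in both cases. The Jordan block produces the
double root $-\frac32$ in the first case, and the two simple roots
$-\frac12,-\frac32$ in the second.

\section{Nearby cycles of the resultant}\label{central}

In this section $\sigma\in(-2,-1]$, and $r$ denotes the denominator of
$\sigma$, that is, the order of $\lambda$. The polynomial $B_m$ vanishes at
$\sigma$ to order $\lfloor m/r\rfloor$, and has no other roots in $\sigma+\BZ$.

\subsection{Rational functions}
Apart from the weight, the following lemma is due to Segal and
Selby~\cite{ss}.

\begin{Lem}\label{rat}
Let $k\geq1$. If $r\nmid k$, then $H^\bullet(\Rat_k,L)=0$. If $k=cr$, then
$H^q(\Rat_k,L)$ is one-dimensional for $q=2k-2c,\ 2k-2c+1$, and is zero
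otherwise. The weight of $H^{2r-1}(\Rat_r,L)$ is $2r$.
\end{Lem}

\begin{proof}
Consider the projection $\Rat_k\to A_k$. If $P$ has $\ell$ distinct roots of
multiplicities $k_1,\ldots,k_\ell$, the fiber over $P$ is
$(\Gm)^\ell\times\BA^{k-\ell}$, and $\rho_k$ restricts to the monomial
$\prod y_i^{k_i}$. So the cohomology of the fiber with compact supports
vanishes unless $P=P_0^r$. The preimage of the locus of $r$-th powers is
$\Rat_c\times\BA^{k-c}$. There $\rho_k=\rho_c^r$, so $L$ is trivial. Hence
$$
H^q_c(\Rat_k,L)=H_c^{q-2(k-c)}(\Rat_c,\BC)(c-k).
$$
The space $\Rat_c$ has the rational cohomology of a circle~\cite{ccmm}, and
$\Rat_1=\BA^1\times\Gm$. It remains to apply Poincar\'e duality.
\end{proof}

\begin{Prop}\label{monic}
We have $b_{\rho_m}=B_m$, and $\nu=\lfloor m/r\rfloor$ for $f=\rho_m$.
\end{Prop}

\begin{proof}
Let $M_P$ be the companion matrix of $P$. The morphism
$GL_m\times X_m\to\mathfrak{gl}_m\times\BC^m$,
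$(g,P,Q)\mapsto(gM_Pg^{-1},gQ)$, is smooth. It pulls
$\det(v,Mv,\ldots,M^{m-1}v)$ back to $\det g\cdot\rho_m$. So $b_{\rho_m}$
divides $B_m$ by~\eqref{walters}. In particular
$\nu=\mu(\sigma)\leq a:=\lfloor m/r\rfloor$.

Take two nonzero forms of degree $m$ with exactly $a$ common roots, each of
multiplicity $r$ in both forms. By Lemmas~\ref{local} and~\ref{rat}, the stalk
of $R^{a(2r-1)}\jmath_*L$ at the corresponding point of $X_m$ is a line of
weight $2ra$. So $\nu\geq a$ by~\ref{weights}a).
\end{proof}

\subsection{Unequal degrees}\label{unequal}
Until~\ref{equal} we assume that $1\leq m<n$ and $r\mid n$, and we take
$f=R_{m,n}$. We set $a:=\lfloor m/r\rfloor$ and $Z:=\{P=0\}$. By
Lemma~\ref{local}a) and Proposition~\ref{monic}, Corollary~\ref{bounds}
applies with $c=m+1$ and $e=n$. The next lemma disposes of the origin.

\begin{Lem}\label{origin}
The module $\Lambda_{-\infty}$ has no nonzero quotient supported at the
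origin of $V_m\times V_n$.
\end{Lem}

\begin{proof}
By Lemma~\ref{euler} such a quotient is a quotient of $J_*$.
By~\ref{weights}c) and duality, it suffices to check that
$H_c^{m+n+2}(U,L^{-1})=0$. We stratify $U$ by the actual degree $k$ of the
polynomial $P$. For $k=m$ the stratum is
$\Gm\times\Rat_m\times\BA^{n+1-m}$. For $k<m$ we have $q_n\neq0$, and the
stratum is $(\Gm)^2\times\Rat_k\times\BA^{n-k}$. Since $\Rat_k$ is smooth and
affine of dimension $2k$, the groups $H^q_c$ of each stratum vanish for
$q<2n+2$. Finally, $m+n+2<2n+2$.
\end{proof}

We will prove three assertions: $\Lambda_{-\infty}=\Lambda_0$;
$\nu=a+1$; and $\eps^a\Lambda_{-\infty}\subset\Lambda_1$ for certain $\sigma$.
The first and the third say that a certain quotient of $\Lambda_{-\infty}$
supported on $Z$ vanishes. By Lemma~\ref{origin} they can be checked on
$\{Q\neq0\}$. The second one is a lower bound, so it also suffices to prove it
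on this open set. Using the action of $GL_2$ and rescaling $Q$, we may and will
replace $V_m\times V_n$ by
$$
X:=V_m\times A_n,\qquad d=m+n+1.
$$
Since $\lambda^n=1$, the local system $L$ descends to a local system $\bar L$
on $\bar U:=U/\Gm\subset\BP^m\times A_n$. The fiber of
$p\colon\bar U\to A_n$ over $Q$ is $\Sym^mC_Q$, where
$C_Q:=\BP^1\setminus\{Q=0\}$. The restriction of $\bar L$ to this fiber is the
symmetric power $\CL_Q^{(m)}$ of the local system $\CL_Q$ on $C_Q$ defined by
$Q(t)^\sigma$. By the K\"unneth formula, $H^\bullet_c(\Sym^mC_Q,\CL_Q^{(m)})$
is the $m$-th graded symmetric power of $H^\bullet_c(C_Q,\CL_Q)$. In
particular, if $Q$ is not an $r$-th power, then
\begin{equation}\label{wedge}
H^\bullet_c(\Sym^mC_Q,\CL_Q^{(m)})=\ex^mH^1_c(C_Q,\CL_Q)[-m].
\end{equation}

\subsection{Generation}
We first show that $b_f$ has no roots $\sigma-k$ with $k>0$.

\begin{Prop}\label{gen}
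We have $\Lambda_{-\infty}=\Lambda_0$.
\end{Prop}

\begin{proof}
The quotient $\Lambda_{-\infty}/\Lambda_0$ is killed by $\eps$, so we have to
show that $J_*=\CD f^\sigma$. Write the points of $X_n$ as $(Q,P)$ with $Q$
monic and $\deg P<n$, and let $F:=\rho_n(Q,P)$. Then $X\subset X_n$ is defined
by $p_{m+1}=\ldots=p_{n-1}=0$, and $f=F|_X$. By Proposition~\ref{monic}, the
$\CD$-module $\BC[X_n][F^{-1}]F^\sigma$ is generated by $F^\sigma$. So we may
assume that $N:=n-m-1$ is positive.

Let $\partial^\gamma$ run over the monomials in the normal derivatives
$\partial_l=\partial/\partial p_l$, $m<l<n$. The $\CD$-module $J_*$ on $X$ is
generated by the restrictions $(\partial^\gamma F^\sigma)|_X$. Let $J_k$ be the
submodule generated by those with $|\gamma|\leq k$. We have
$J_0=\CD f^\sigma$, and $J_*/J_0$ is supported on $Z$. Fix $k\geq1$. For
$|\gamma|=k$ let $u_\gamma\in J_k/J_{k-1}$ be the class of
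$(\partial^\gamma F^\sigma)|_X$. We must prove that $u_\gamma=0$.

The element $u_\gamma$ is homogeneous of degree $n\sigma-k$ in $P$. If it is
nonzero, then some $p^\alpha u_\gamma\neq0$ is killed by $p_0,\ldots,p_m$, and
so has degree $-m-1$. This gives $|\alpha|=-n\sigma+k-m-1>N$. Hence it is
enough to show that $(p_0,\ldots,p_m)^Nu_\gamma=0$.

For $1\leq i\leq n-1$ write $t^iP\equiv\sum_{l<n}c_{il}t^l\pmod Q$. The
$c_{il}$ are polynomials on $X_n$, linear in $P$. As $F$ is the norm of $P$ in
$\BC[t]/(Q)$, the vector field $\theta_i=\sum_{l<n}c_{il}\partial_l$ satisfies
$\theta_iF^\sigma=\sigma\operatorname{tr}(t^i)F^\sigma$, where the trace
depends on $Q$ only. We apply $\partial^{\gamma'}$ with $|\gamma'|=k-1$ to this
identity and restrict to $X$. The commutator $[\partial^{\gamma'},\theta_i]$
has order at most $k-1$. Therefore
$$
\sum_{m<l<n}c_{il}|_X\cdot u_{\gamma'+e_l}=0,\qquad1\leq i\leq n-1.
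$$
So all the $u_\gamma$ are killed by the $N\times N$ minors of the matrix
$(c_{il}|_X)$, $1\leq i\leq n-1$, $m<l<n$.

These minors lie in the free $\BC[A_n]$-module of forms of degree $N$ in
$p_0,\ldots,p_m$. We claim that they generate it. They are homogeneous for the
grading $\deg q_l=n-l$, $\deg p_l=-l$. By the graded Nakayama lemma we may
therefore set $Q=t^n$, so that $c_{il}=p_{l-i}$. The minor with rows
$i_1<\ldots<i_N$ has the diagonal term $\prod_hp_{m+h-i_h}$. These terms run
over all the monomials of degree $N$, once each. Any other term of the same
minor has a strictly larger sum of squares of indices. So the minors form a
basis, which proves the claim.
\end{proof}

\subsection{Jordan blocks}
Next we show that the nilpotency order does increase along $Z$.

\begin{Prop}\label{jordan}
We have $\nu=a+1$.
\end{Prop}

\begin{proof}
We need $\nu\geq a+1$. If $n=m+1$, then $X=X_n$, and $\nu=n/r=a+1$ by
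Proposition~\ref{monic}. So let $n\geq m+2$.

Suppose $r=1$, and let $Q$ be squarefree. The stalk of $R\jmath_*L$ at $(0,Q)$
is the cohomology of the complement of $n$ linear hyperplanes in general
position in $\BC^{m+1}$. In degree $m+1$ it is nonzero of weight $2m+2$.
So $\nu\geq m+1$ by~\ref{weights}a).

Suppose $r\geq2$. We take $Q_0=Q'\prod_{i=1}^a(t-x_i)^r$, where the $x_i$ and
the $n-ar$ roots of $Q'$ are all distinct. Let $K_0$ be the stalk of
$R\jmath_*L$ at $(0,Q_0)$. Let $\CF$ be the restriction to
$\BP^m\times\{Q_0\}$ of the derived direct image of $\bar L$ under
$\bar U\hookrightarrow\BP^m\times A_n$. The contraction principle and proper
base change give the Gysin sequence
\begin{equation}\label{gysin}
H^{q+1}(K_0)\to H^q(\BP^m,\CF)(-1)\to H^{q+2}(\BP^m,\CF).
\end{equation}

By Lemmas~\ref{local}b) and~\ref{rat}, the stalk of $\CF$ at $P$ vanishes
unless $P$ is prime to $Q'$ and has order $0$ or $\geq r$ at each $x_i$. For
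$I\subset\{1,\ldots,a\}$ we set $Q^I:=Q_0/\prod_{i\in I}(t-x_i)^r$ and
$$
S_I:=\Big\{P=P_1\prod_{i\in I}(t-x_i)^r:\ P_1\text{ is prime to }Q^I\Big\}
\simeq\Sym^{m-r|I|}C_{Q^I}.
$$
Thus the stalks of $\CF$ vanish outside the disjoint union of the $S_I$.

For $Q$ near $Q_0$ we write $Q=Q''\prod_{i\in I}Q_i$ with $Q_i$ monic and close
to $(t-x_i)^r$. Then $f=h\cdot\prod_{i\in I}\rho_r(Q_i,P\bmod Q_i)$, where $h$
is the resultant of $P$ and $Q''$. The map
$(P,Q)\mapsto(Q_i,P\bmod Q_i)_{i\in I}$ is a submersion because $r|I|\leq m$.
On the cone over $S_I$ this map is constant, and $h$ is invertible. It follows
that the cohomology sheaves of $\CF|_{S_I}$ are the graded pieces of
$H^\bullet(\Rat_r,L)^{\otimes I}\otimes\CL_{Q^I}^{(m-r|I|)}$. The polynomial
$Q^I$ has a simple root. So by~\eqref{wedge} and Lemma~\ref{rat},
$$
H^q_c(S_I,\CF)=0\quad\text{for}\quad q>(m-r|I|)+|I|(2r-1)=m+|I|(r-1).
$$
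Let $k:=m+a(r-1)$. We conclude that $H^q(\BP^m,\CF)=0$ for $q>k$. Moreover,
the linear subspace of multiples of $\prod_i(t-x_i)^r$ meets only the stratum
with $|I|=a$, and its complement contributes only in degrees $<k$. Hence
$$
H^k(\BP^m,\CF)\simeq H^{2r-1}(\Rat_r,L)^{\otimes a}\otimes
\ex^{m-ar}H^1_c(C_{Q'},\CL_{Q'}).
$$
The monodromy of $\CL_{Q'}$ is nontrivial at every puncture. So
$H^1_c(C_{Q'},\CL_{Q'})$ is pure of weight $1$, and its dimension is
$n-ar-2\geq m-ar$. Thus $H^k(\BP^m,\CF)$ is nonzero of weight
$2ra+m-ar=k+a$. By~\eqref{gysin}, $H^{k+1}(K_0)$ has a nonzero piece of weight
$k+a+2$. So $\nu\geq a+1$ by~\ref{weights}a).
\end{proof}

\subsection{The Burau representation}\label{burau}
Now we assume in addition that
\begin{equation}\label{beta}
\beta:=-(\sigma+1)\geq\frac{m+1}n.
\end{equation}
Since $\beta\leq1-\frac1r$, this implies $r\geq2$ and $m<n-\frac nr$.

Let $\Psi_Z\subset\Psi$ be the largest submodule supported on $Z$. We view it
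as a perverse sheaf on $Z=A_n$. We call a perverse sheaf on $A_n$ {\em tight}
if it has no nonzero quotient supported on a proper closed subset. A tight
sheaf coincides with any subobject of the same generic rank. A perverse sheaf
is tight if, for every proper irreducible closed subset $W$, its stalk at a
general point of $W$ vanishes in degree $-\dim W$.

Let $Y\subset A_n$ be the locus of $r$-th powers; it has dimension $n/r$.
We set $\CM_m:=Rp_!\bar L[m+n]$. We define $\CM_{m'}$ for $0\leq m'<m$ in the
same way; in particular $\CM_0=\BC[n]$.

\begin{Lem}\label{tight}
The complex $\CM_m$ is a tight perverse sheaf. It is isomorphic, compatibly
with weights, to $\Psi_Z\subset J_!$.
\end{Lem}

\begin{proof}
The morphism $p$ is affine, so $\CM_m$ lies in perverse degrees $\geq0$.
By~\eqref{wedge}, its stalks outside $Y$ lie in degree $-n$. Its stalks on $Y$
lie in degrees $\leq m-n<-\dim Y$. So $\CM_m$ is perverse and tight.

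By Lemma~\ref{euler} we have $\Psi_Z\subset\ker\eps=\ker(J_!\to J_*)$. As $J_*$
has no nonzero submodule supported on $Z$, the module $\Psi_Z$ is the largest
submodule of $J_!$ supported on $Z$. Thus
$\Psi_Z={}^pH^0(\imath^!J_!)={}^pH^0(\pi_!J_!)$. The $\Gm$-bundle $U\to\bar U$
gives a triangle $\CM_m\to\pi_!J_!\to\CM_m(-1)[-1]$, and the lemma follows.
\end{proof}

Over the open set of squarefree polynomials, $\CM_m$ is the shifted local
system with fiber $\ex^mH$, where $H:=H^1_c(C_Q,\CL_Q)=H^1(C_Q,\CL_Q)$ has
dimension $n-2$. The braid group acts on $H$ by the Burau representation at a
root of unity, which has the following description (see e.g.~\cite{mc}). The
$i$-th standard generator acts as $1+N_i$, where $N_i=v_i\otimes\phi_i$ has
rank one. The vectors $v_i$ span $H$, and the covectors $\phi_i$ span $H^*$.
We have $\phi_i(v_{i\pm1})\neq0$, and $\phi_i(v_i)=0$ if and only if
$\lambda=-1$. For $\lambda=-1$ the action preserves the intersection form,
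which is symplectic.

Let $\fg\subset\mathfrak{gl}(H)$ be the Lie algebra generated by the $N_i$.
A nonzero $\fg$-submodule of $H$ contains some $v_i$, and then all of them. So
$H$ is irreducible. By a theorem of Cartan~\cite{gqs}, an irreducible linear
Lie algebra containing an operator of rank one is $\mathfrak{sl}$,
$\mathfrak{gl}$, $\mathfrak{sp}$, or $\mathfrak{sp}\oplus\BC$. If
$\lambda\neq-1$, then $N_i$ has nonzero trace, whence $\fg=\mathfrak{gl}(H)$.
If $\lambda=-1$, then $\fg=\mathfrak{sp}(H)$.

As $N_i$ has rank one, the $i$-th generator acts on $\ex^mH$ as $1$ plus the
derivation $N_i$. So $\ex^mH$ has the same submodules, and the same morphisms
between them, for the braid group and for $\fg$. If $\lambda\neq-1$ it is
irreducible, and we set $\ex^m_0H:=\ex^mH$. If $\lambda=-1$, we have
$m\leq g:=\frac12\dim H$, and $\ex^mH$ is a sum of pairwise nonisomorphic
irreducible modules. In this case we denote by $\ex_0^mH$ the primitive
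summand, that is, the kernel of the contraction to $\ex^{m-2}H$.

We set $G:=\Lambda_1/\Lambda_\infty$. This is a submodule of $\Psi_Z$.

\begin{Lem}\label{generic}
The generic fiber of $G$ contains $\ex^m_0H$.
\end{Lem}

\begin{proof}
Consider the functor ${}^pH^0\pi_*$ of top de Rham cohomology along $V_m$. It
is the identity on the modules supported on $Z$. By the contraction principle
it kills the image of $J_!\to J_*$, which is the minimal extension. Applying it
to $G\to\Psi/\eps\Psi=J_*/\operatorname{im}J_!$, we get a morphism
$G\to{}^pH^0\pi_*J_*$. Over a squarefree $Q$ the fiber of the target is
$$
H^{m+1}(\{P:f(P,Q)\neq0\},L)\simeq H^m(\Sym^mC_Q,\CL_Q^{(m)})=\ex^mH.
$$
By~\eqref{beta}, the element $p_m^{n\beta-m-1}f^{s+1}$ belongs to $\Lambda_1$.
Its image is the class of $p_m^{n\beta-m-1}f^{-\beta}dp_0\cdots dp_m$. In the
coordinates $P=p_m\prod(t-x_i)$ this form equals
$$
\pm\frac{dp_m}{p_m}\wedge\prod_{i<j}(x_i-x_j)\prod_iQ(x_i)^{-\beta}dx_i.
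$$
So its class is proportional to $\eta_0\wedge\ldots\wedge\eta_{m-1}$, where
$\eta_k=t^kQ^{-\beta}dt$. Since $\beta<1$ and $k\leq n\beta-2$, the $\eta_k$ are
holomorphic differentials on the smooth projective model of the curve
$y^r=Q(t)$. Hence they are linearly independent in $H$, and for $\lambda=-1$
they span an isotropic subspace. Thus the generic fiber of $G$ admits a
morphism to $\ex^mH$ whose image contains a nonzero vector of $\ex^m_0H$. The
description of $\ex^mH$ above now implies the lemma.
\end{proof}

\begin{Prop}\label{split}
Under the assumption~\eqref{beta} we have
$\eps^a\Lambda_{-\infty}\subset\Lambda_1$.
\end{Prop}

\begin{proof}
We know that $\eps^a\Psi\subset\Psi_Z=\CM_m$, and we need $\eps^a\Psi\subset G$.
If $\lambda\neq-1$ or $m=1$, then $G=\Psi_Z$ by Lemmas~\ref{tight}
and~\ref{generic}. So let $\lambda=-1$ and $2\leq m\leq g$.

Let $\CE$ be the direct image with compact supports of the local systems
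$\CL_Q$ along the family of curves $C_Q$, $Q\in A_n$, shifted by $[1]$. By the
K\"unneth formula, $\CM_m=(\ex^m\CE)[n]$. The cup product and the trace define
a pairing $\CE\otimes\CE\to\BC(-1)$, and hence a contraction morphism
$$
\kappa\colon\CM_m\to\CM_{m-2}(-1)
$$
compatible with weights. It is generically surjective. Its target is tight, so
it is surjective. Let $T:=\ker\kappa$. The generic fiber of $T$ is $\ex^m_0H$.

We claim that $T$ is tight. The stalks of $T$ on $Y$ lie in degrees
$\leq m-n<-\dim Y$. Outside $Y$ they lie in degrees $-n$ and $1-n$, and the
cohomology in degree $1-n$ is the cokernel of the contraction
$\ex^m\CE_Q\to\ex^{m-2}\CE_Q$. It remains to see that this cokernel vanishes at
a general point $Q$ of any divisor. Such a $Q$ is squarefree, or has just one
double root. So $\CE_Q=H^1_c(C_Q,\CL_Q)$ is the sum of the radical of the
pairing and a symplectic space $H'$ of dimension $\geq2g-2$. The contraction
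$\ex^kH'\to\ex^{k-2}H'$ is surjective for all $k\leq g$. This proves the claim.
By Lemma~\ref{generic} we get $T\subset G$.

Finally we check that $\kappa(\eps^a\Psi)=0$. By~\ref{weights}b), $\eps^a\Psi$
is pure of weight $m+n-a$. Suppose $m\geq3$. For the resultant $R_{m-2,n}$ we
have $\nu\leq\lfloor\frac{m-2}2\rfloor+1=a$ by Corollary~\ref{bounds}a). So
by Lemma~\ref{tight} and~\ref{weights}a), the weights of $\CM_{m-2}(-1)$ are at
least $(m+n-1)-a+2>m+n-a$. If $m=2$, then $\CM_0(-1)$ has weight
$n+2>m+n-a$. In both cases $\eps^a\Psi\subset T\subset G$.
\end{proof}

\subsection{Equal degrees}\label{equal}
Now let $f=R_{n,n}$ on $V_n\times V_n$ with $n\geq2$. We drop the assumption
$r\mid n$. The group $GL_2$ acts on the pairs $(P,Q)$ by linear combinations,
and $f(g(P,Q))=(\det g)^nf(P,Q)$. On $U$ we have $(p_n,q_n)\neq0$. So the
action map $SL_2\times\Rat_n\to U$ is an $\BA^1$-bundle, and
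$$
H^{2n+2}(U,L)=H^3(SL_2)\otimes H^{2n-1}(\Rat_n,L).
$$
By Lemma~\ref{rat}, this group vanishes if $r\neq n$. If $r=n$, it is a line of
weight $2n+4$.

\begin{Prop}\label{szego}
If $r=n$, then $\Lambda_{-\infty}=\Lambda_0$.
\end{Prop}

\begin{proof}
By Lemma~\ref{local}a) and Proposition~\ref{monic}, the module
$\Lambda_{-\infty}/\Lambda_0$ is supported at the origin. By Lemma~\ref{euler}
it equals $J_*/\CD f^\sigma$. Its top de Rham cohomology is the quotient of the
line $H^{2n+2}(U,L)$ by the classes of the forms $hf^\sigma dP\,dQ$ with
polynomial $h$. So it suffices to find one such form which is not exact on $U$.
We write $\sigma=-1-j/n$, where $0<j<n$ is prime to $n$, and we take
$$
\omega:=(p_nq_0-p_0q_n)^{j-1}f^\sigma dP\,dQ.
$$

We use the Szeg\H o recursion (see~\cite{si}), with the Verblunsky
coefficients and their conjugates treated as independent variables. Let
$g_n\in GL_2$, and for $1\leq k<n$ let
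$g_k=\left(\begin{smallmatrix}1&u_k\\ v_k&1\end{smallmatrix}\right)$ with
$u_kv_k\neq1$. We set
$$
\binom{P_0}{Q_0}=\binom11,\qquad
\binom{P_k}{Q_k}=g_k\binom{tP_{k-1}}{Q_{k-1}}.
$$
For $k<n$ the polynomial $P_k$ is monic of degree $k$, and $Q_k(0)=1$. Hence
$R_{k,k}(P_k,Q_k)=(\det g_k)^kR_{k-1,k-1}(P_{k-1},Q_{k-1})$ for all $k\leq n$.
The coefficients of $t^k$ and $t^0$ in $(P_k,Q_k)$ form the matrix $g_k$. The
other $k-1$ columns of coefficients are obtained by applying $g_k$ to the free
coefficients of $(P_{k-1},Q_{k-1})$. So the Jacobian of the $k$-th step is
$\pm(\det g_k)^{k-1}$. Thus $(g_1,\ldots,g_n)\mapsto(P_n,Q_n)$ is a morphism to
$U$, and the pullback of $\omega$ is
$$
\pm\frac{dg_n}{(\det g_n)^2}\wedge\prod_{k=1}^{n-1}(1-u_kv_k)^{c_k-1}du_k\,dv_k,
\qquad c_k=-\frac{kj}n\notin\BZ.
$$
The first factor is the invariant volume form of $GL_2$, which is not exact.
For the other factors, consider the linear functional
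$$
u^iv^{i'}(1-uv)^{c+l-1}du\,dv\ \mapsto\
\frac{\delta_{ii'}\,i!}{(c+l)(c+l+1)\cdots(c+l+i)},\qquad l\in\BZ.
$$
For $\operatorname{Re}c\gg0$ it is, up to a constant, the integral over the
disc $v=\bar u$, $|u|<1$. By Stokes' formula and rationality in $c$, it is well
defined and kills the exact forms for every $c\notin\BZ$. Its value on
$(1-uv)^{c-1}du\,dv$ is $1/c$. So no factor is exact, and by the K\"unneth
formula neither is $\omega$.
\end{proof}

\section{Bernstein--Sato polynomials and zeta functions of resultants}

\subsection{The main formula}
We can now collect the results of Section~\ref{central}.

\begin{Thm}\label{main}
The Bernstein--Sato polynomial of $R_{m,n}$ is given by~\eqref{mn} for
$1\leq m<n$, and by~\eqref{nn} for $m=n\geq1$.
\end{Thm}

\begin{proof}
We compare the two sides on each class $\sigma+\BZ$, where
$\sigma\in(-2,-1]$ has denominator $r$. Let $a=\lfloor m/r\rfloor$.

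Suppose $m<n$. We apply Corollary~\ref{bounds} to $Z=\{P=0\}$, with
$c=m+1$ and $e=n$. If $r\nmid n$, then $\mu(\sigma)=a$ and there are no other
roots in the class, as required. Let $r\mid n$. By Proposition~\ref{gen} the
only possible roots in the class are $\sigma$ and $\sigma+1$. Exactly one of
these two numbers has the form $-(m+j)/n$ with $1\leq j\leq n$.

a) If it is $\sigma$, then $\sigma+1>-(m+1)/n$. So $\mu(\sigma+1)=0$ by
Corollary~\ref{bounds}b), and $\mu(\sigma)=\nu=a+1$ by
Proposition~\ref{jordan}.

b) If it is $\sigma+1$, then~\eqref{beta} holds. So $\mu(\sigma)=a$ by
Proposition~\ref{split}. Since $\nu=a+1$, we have
$\Lambda_1\neq\Lambda_\infty$. Hence $\sigma+1$ is a root, and it is simple by
Corollary~\ref{bounds}b).

This proves~\eqref{mn}. The polynomial $R_{1,1}$ is the $2\times2$
determinant, for which~\eqref{nn} is the classical $(s+1)(s+2)$. Suppose
$m=n\geq2$. We apply Corollary~\ref{bounds} to $Z=\{0\}$, with $c=2n+2$ and
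$e=2n$. As $\sigma+1>-c/e$, we have $\Lambda_1=\Lambda_\infty$. If $r\neq n$,
then $H^{2n+2}(U,L)=0$ by~\ref{equal}. So $\Lambda_{-\infty}=\Lambda_0$ and
$\mu(\sigma)=a$ by Corollary~\ref{bounds}c). If $r=n$, then $a=1$, and
$\nu\geq2$ by~\ref{equal} and~\ref{weights}a). So $\nu=2$. By
Proposition~\ref{szego}, $\sigma$ is the only root in its class, and
$\mu(\sigma)=2$.
\end{proof}

\subsection{Igusa zeta functions}
Let $K$ be a finite extension of $\BQ_p$, with a uniformizer $\varpi$ and a
residue field of $q$ elements. For a locally constant compactly supported
function $\phi$ on $(V_m\times V_n)(K)$ we set
$\zeta_\phi(s):=\int\phi\,|R_{m,n}|^s$. The strong monodromy conjecture predicts
that the real parts of its poles are roots of $b_{R_{m,n}}$.

\begin{Cor}\label{igusa}
If $\zeta_\phi$ has a pole of order $k$ at $s_0$, then $\operatorname{Re}s_0$
is a root of $b_{R_{m,n}}$ of multiplicity at least $k$.
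\end{Cor}

\begin{proof}
Let $m\leq n$. The function $\phi(P,Q)-\phi(\varpi^{-1}P,Q)$ vanishes near
$\{P=0\}$, and its zeta function is $(1-q^{-ns-m-1})\zeta_\phi$. By
Lemma~\ref{local}a), which is valid over $K$, this is a
$\BC[q^{\pm s}]$-linear combination of zeta functions of $\rho_m$. The latter
are zeta functions of $R_{m-1,m}$. By induction on $m$, the product
$(1-q^{-ns-m-1})\prod_{k=1}^m(1-q^{-k(s+1)})\cdot\zeta_\phi$ is entire. By
Theorem~\ref{main}, $(s+\frac{m+1}n)(s+1)^m$ divides $b_{R_{m,n}}$.
\end{proof}

\section{The case of the discriminant}\label{last}

\subsection{Top cohomology}
Let $f=\Delta_n$ on $V_n$, with $n\geq3$. It is homogeneous of degree $2n-2$.
In this section $\sigma\in[-\frac32,-\frac12)$, and $r$ denotes the denominator
of $\sigma+\frac12$, that is, the order of $-\lambda$.

\begin{Lem}\label{top}
The group $H^{n+1}(U,L)$ is nonzero if and only if $r=n-1$. Its weights are
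$\geq n+3$.
\end{Lem}

\begin{proof}
For $k\geq2$ let $\Conf_k\subset A_k$ be the set of squarefree polynomials,
with the local system $L$ defined by the discriminant. It is the product of
$\BA^1$ and the complement of a weighted homogeneous hypersurface in
$\BA^{k-1}$. So $H^k(\Conf_k,L)=0$, and the weights of $H^{k-1}(\Conf_k,L)$ are
$\geq k$ by~\ref{weights}c). The standard complex for the cohomology of the
braid group~\cite{dps} presents $H^{k-1}(\Conf_k,L)$ as the quotient of $\BC$
by the Gaussian binomial coefficients $\binom ki_z$, $0<i<k$, at
$z=-\lambda^{\pm1}$. They all vanish exactly when $z$ is a primitive $k$-th
root of unity. So this group is nonzero if and only if $r=k$.

If $\lambda^{2n-2}\neq1$, then $r\neq n-1$ and $H^\bullet(U,L)=0$. Otherwise
$L$ descends to a local system $\bar L$ on the affine variety $\bar U=U/\Gm$,
and $H^{n+1}(U,L)=H^n(\bar U,\bar L)(-1)$. The forms with a root at $\infty$
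make up a smooth divisor $\Conf_{n-1}\subset\bar U$, whose complement is
$\Conf_n$. On both pieces $\bar L$ restricts to $L$. The lemma follows from the
exact sequence
\[
H^{n-1}(\Conf_n,L)\to H^{n-2}(\Conf_{n-1},L)(-1)\to H^n(\bar U,\bar L)\to0.
\qedhere
\]
\end{proof}

\subsection{Symmetry of the roots}
D'Andrea and Chipalkatti~\cite{dc} proved that for $n\geq3$ the Jacobian ideal
of $\Delta_n$ is perfect of height $2$. In other words, $\{\Delta_n=0\}$ is a
free divisor. It is also locally quasi-homogeneous. Indeed, $\Delta_n$ is
homogeneous, and near a nonzero form it is a unit times a product of
discriminants of monic polynomials in separate variables. According
to~\cite{nm}, the Bernstein--Sato polynomial of a locally quasi-homogeneous
free divisor satisfies
\begin{equation}\label{sym}
b_f(-2-s)=\pm b_f(s).
\end{equation}

\begin{Thm}\label{disc}
For $n\geq2$ the Bernstein--Sato polynomial of $\Delta_n$ is given
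by~\eqref{dn}.
\end{Thm}

\begin{proof}
The polynomial $\Delta_2$ is a nondegenerate quadratic form in three
variables, so $b_{\Delta_2}=(s+1)(s+\frac32)$. Let $n\geq3$. The
$GL_2$-translates of $\Gm\times A_n$ cover $V_n\setminus\{0\}$. So
by~\eqref{opdam} the Bernstein--Sato polynomial of $\Delta_n$ away from the
origin is $O_n$. Its roots lie in $(-\frac32,-\frac12)$. Let $a$ be its order
of vanishing at $\sigma$.

We apply Corollary~\ref{bounds} to $Z=\{0\}$, with $c=n+1$ and $e=2n-2$. Since
$-c/e<-\frac12$, all the roots of $b_f$ are less than $-\frac12$.
By~\eqref{sym} they are greater than $-\frac32$. So $\sigma$ is the only
possible root in its class, and $\mu(\sigma)=\nu$. If $r\neq n-1$, then
$\mu(\sigma)=a$ by Lemma~\ref{top} and Corollary~\ref{bounds}c). If $r=n-1$,
then $a=\lfloor\frac n{n-1}\rfloor=1$, while $\nu\geq2$ by Lemma~\ref{top}
and~\ref{weights}a). Hence $\mu(\sigma)=2$ by Corollary~\ref{bounds}a).
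\end{proof}

\end{document}
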